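\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}\newcommand{\Prob}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}\newcommand{\cB}{\mathcal B}\newcommand{\cQ}{\mathcal Q}
\newcommand{\sh}{\mathsf h}\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\title{A Limit Law for the Cover Time of Free Planar Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

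\begin{abstract}
We study the cover time of simple random walk on the lattice approximation of a planar domain with free boundary conditions. Suppose that, apart from finitely many corners, the boundary is locally Lipschitz with constant smaller than $1$; this includes all $C^1$ domains and all polygons. We show that the positions and hitting times of the last visited clusters converge to a Cox process, driven by the critical chaos of the zero-average Neumann free field. In particular the cover time has a randomly shifted Gumbel limit. For these domains this proves a conjecture of Louidor and Saglietti. The threshold $1$ is sharp: for every $L>1$ there is an $L$-Lipschitz domain in which the conjecture fails already at leading order.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

\subsection{Setup and main results}
Let $D\subset\R^2$ be a bounded Lipschitz domain containing the origin, and for $N>1$ put
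\[
D_N:=\{x\in\Z^2:\ d(x/N,D^c)>1/N\},\qquad n:=\log N .
\]
Let $\G_N$ be the component of the origin in the subgraph of $\Z^2$ induced by $D_N$. No vertices are identified, so the boundary conditions are \emph{free}. (A sharp corner may cut off some vertices, but $|\G_N|\sim|D_N|$.) A continuous time random walk starts at the origin and crosses each edge of $\G_N$ at rate $1$. Write $\tau_x$ for the hitting time of $x$, $T_N:=\max_x\tau_x$ for the cover time, $X_N$ for the vertex visited last, and
\[
s_x:=\frac1n\Big(\frac{2\pi\tau_x}{|\G_N|}-2n^2+n\log n\Big).
\]

We call $D$ \emph{$L$-Lipschitz} if, near each boundary point and after a rotation, it coincides with the region above the graph of an $L$-Lipschitz function. We call $D$ \emph{admissible} if there are $L<1$, $c>0$ and a finite set $P\subset\partial D$ such that this holds in the disc of radius $c\,(d(z,P)\wedge1)$ around every $z\in\partial D\setminus P$. All $L$-Lipschitz domains with $L<1$ are admissible. So are all piecewise $C^1$ domains without cusps.

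Normalize continuum Gaussian free fields (GFF) to have covariance $-\log|x-y|+O(1)$. For such a field $\sh$, let $\sh_\delta$ be its convolution with a smooth radial mollifier supported in the disc of radius $\delta$. Its critical chaos is the vague limit in probability
\begin{equation}\label{e:Z}
Z_{\sh}(dx):=c_\star\lim_{\delta\downarrow0}\sqrt{\log(1/\delta)}\;\delta^2e^{-2\sh_\delta(x)}\,dx .
\end{equation}
The universal constant $c_\star$ is the one for which the wired limit law takes the form~\eqref{e:LS}. From now on $\sh$ is the GFF on $D$ with Neumann boundary conditions and $\int_D\sh=0$, and $Z:=Z_\sh$.

\begin{mainthm}\label{t:A}
Let $D$ be admissible. Then $0<Z(D)<\infty$ a.s. If $r_N\to\infty$ and $r_N/N\to0$, then
\[
\sum_{x\in\G_N}1_{\{\tau_x\ge\tau_y\text{ for all }|y-x|\le r_N\}}\,\delta_{(x/N,\,s_x)}
\ \Longrightarrow\ \mathrm{PPP}\big(Z(dx)\otimes e^{-s}ds\big)
\]
vaguely on $\ol D\times(-\infty,\infty]$. In particular, for $s\in\R$ and Borel $A$ with $|\partial A|=0$,
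\[
\Prob\Big(\frac{T_N}{|\G_N|}\le\frac{2n^2-n\log n+sn}{2\pi},\ \frac{X_N}N\in A\Big)\longrightarrow
\E\Big[\frac{Z(A)}{Z(D)}\exp\big(-e^{-s}Z(D)\big)\Big].
\]
\end{mainthm}

Thus $\sqrt{T_N/|\G_N|}-\frac1{\sqrt\pi}\log N+\frac1{4\sqrt\pi}\log\log N$ is tight and converges in law. The bound on the Lipschitz constant cannot be raised.

\begin{mainthm}\label{t:B}
For every $L>1$ there are an $L$-Lipschitz Jordan domain $D$ and $\eps>0$ such that
\[
\Prob\Big(T_N\ge\frac{1+\eps}{\pi}\,|\G_N|\log^2N\Big)\longrightarrow1 .
\]
\end{mainthm}

We do not decide the case of a general $1$-Lipschitz domain. Nor do we identify the microscopic shape of the late clusters.

\subsection{Context and historical background}
On the torus, the leading order of the cover time is due to Dembo, Peres, Rosen and Zeitouni~\cite{DPRZ}. The second order is due to Belius and Kistler~\cite{BK} for Brownian motion and to Abe~\cite{Abe} for the walk. Tightness was conjectured by Bramson and Zeitouni~\cite{BZ}, and first proved for Brownian motion on the sphere~\cite{BRZ}. The link between cover times and the GFF was developed in~\cite{DLP,Zhai}.

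The closest works are those of Louidor and Saglietti on \emph{wired} domains. They proved tightness in~\cite{LS24}, and found the joint limit of the cover time and the last visited vertex in~\cite{LS26}. Both papers conjecture the same behaviour under periodic and free boundary conditions, the first for all domains with rectifiable boundary. The periodic limit law was recently obtained by Zhou~\cite{Zhou} for the walk, and by Dembo, Rosen and Zeitouni~\cite{DRZ} for Brownian motion. In the free case we know of no earlier result on tightness, even for the square. Theorem~\ref{t:A} proves the free conjecture for admissible domains, and Theorem~\ref{t:B} disproves it in general.

The free case has a difficulty which the other two lack. On a flat free boundary the Green function is twice as large as in the bulk, while there are $N$ vertices instead of $N^2$. These effects cancel exactly, so the boundary competes with the bulk at leading order. It loses only at second order, and a rough boundary can win.

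We use the results of~\cite{LS24,LS26} as input, and several ideas are borrowed. Lemma~\ref{l:cox} is an approximate version of Werner's Markov property of loop soups~\cite[Proposition~7]{Wer}. The split of time into two phases behind Lemma~\ref{l:cover} comes from~\cite{CLS,LS24}. Identifying a measure through its behaviour in small cells follows Biskup and Louidor~\cite{BL}. An average over time is also used in~\cite{Zhou} to reach deterministic times.

\section{Top-level proof}
In this section we derive Theorem~\ref{t:A} from four statements, which are proved later. The domain is admissible everywhere except in Section~\ref{s:B}.

\subsection{Notation}
From now on each lattice edge has rate (conductance) $c_{xy}=1/(2\pi)$. For a finite network with a root $\rho$, let $G$ be the Green function of the walk killed at $\rho$, and $h$ the centered Gaussian field with covariance $G$. Then $R(x,y)=\Var(h(x)-h(y))$ is the effective resistance. The Dirichlet energy is $\cE(u)=\sum_{\{x,y\}}c_{xy}(u(x)-u(y))^2$, and $\ol u$ is the average of $u$ over all vertices.

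Start the walk at $\rho$. We write $\ell_t$ for its local times at \emph{root time} $t$, i.e.\ when it has spent time $t$ at $\rho$, and $V_t$ for the set of unvisited vertices. \emph{Level} $a$ means root time $a^2/2$. \emph{Real level} $a$ means actual time $a^2/2$ times the number of vertices. Put
\[
a_n:=2n-\tfrac12\log n ,
\]
and let $V_N(b)$ be the unvisited set of the walk on $\G_N$ at real level $a_n+b$. This time corresponds to $s=2b+o(1)$ in Theorem~\ref{t:A}.

Random sets $S_N\subset\Z^2$ are \emph{clustered} if for each $\delta>0$,
\[
\lim_{r\to\infty}\limsup_{N\to\infty}\Prob\big(|S_N|>r\ \text{ or }\ r<|x-y|<N^{1-\delta}\text{ for some }x,y\in S_N\big)=0 .
\]
Their clusters are the classes generated by the relation $|x-y|\le\sqrt N$. The \emph{cluster process} has one atom at $x/N$ for each cluster, with $x$ any of its points. Finally, $A_\delta:=\{x\in\G_N: d(x/N,\partial D)\le\delta\}$.

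\subsection{Reduction to Poissonian excursions}
Split the vertices of a network into $F$ and $U$, and let $G_U$ be the Green function killed on $F$. For $f:F\to[0,\infty)$ define a measure on excursions from $F$ through $U$ by
\[
\nu_f(d\omega):=\tfrac12\sum_{x\in F,\ x'\in U}f(x)\,c_{xx'}\,\Prob_{x'}(d\omega)\,f(\omega_{\tau_F}).
\]
Let $V^F(f)$ be the set of vertices of $U$ missed by a Poisson process of intensity $\nu_{f^+}$. It decreases with $f$. For $f\equiv a$ it is the unvisited set at level $a$ of the walk with $F$ contracted to a root. Functions on $F$ are always extended harmonically to $U$.

Choose $z_*\in D$ and a finite family $\cQ$ of closed squares from a shifted grid of mesh $\eps$. We require that their union is connected, lies in $D$ and has $z_*$ in its interior. The \emph{skeleton} consists of the sides of these squares and a horizontal segment joining $z_*$ to the nearest vertical side. The \emph{cells} are the interiors of the squares which do not contain $z_*$.

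Let $\wh\G_N$ be $\G_N$ with the disc $K$ of radius $Nn^{-5}$ around $Nz_*$ contracted to a root $\rho$. Let $F$ consist of $\rho$ and the lattice version of the skeleton, with mesh $2\lfloor\eps N/2\rfloor$. Let $\psi$ be the harmonic extension of $h|_F$, and put $\varphi_N:=\psi-\ol\psi$. Finally, let $\kappa$ be a number with $\sum_{x,y}G_U(x,y)\le\kappa^2|\wh\G_N|^2$ for large $N$. Below, $V^F$ is sampled conditionally on $\varphi_N$.

\begin{prop}[Reduction]\label{p:red}
Let $A\subset\ol D$ be compact and disjoint from the skeleton. Let $\cB$ be the family of sets which contain a member of $\mathcal S_N$, where $\mathcal S_N$ is a family of subsets of $NA$ of uniformly bounded size. For $b\in\R$ and $M_1,M_2>0$,
\[
\Prob\big(V_N(b)\in\cB\big)\le\Big(1+\frac{M_2}{M_1}\Big)\Prob\big(V^F(a_n+b-M_1-M_2+\varphi_N)\in\cB\big)+\frac{C\kappa^2}{M_1M_2}+o(1),
\]
with $C$ absolute. If $z_*=0$, the same holds with $\notin\cB$ in place of $\in\cB$ and $+M_1+M_2$ in place of $-M_1-M_2$.
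\end{prop}

\begin{lem}\label{l:harm}
One can take $\kappa<\infty$, and $\kappa^2\le C_D(\eps^2+|D\setminus\bigcup\cQ|)$ if $\cQ$ covers half of $D$. With probability tending to one, $\max_F|\varphi_N|\le1.6n$. The maximum of $|\varphi_N(N\cdot)|$ over a compact subset of $\ol D$ disjoint from the skeleton is tight.

Along subsequences, $\varphi_N(N\cdot)$ converges in law, locally uniformly on the cells, to a harmonic function $\varphi$. There is a coupling in which
\begin{equation}\label{e:GM}
\varphi+\sh^Q=\sh+\chi\quad\text{on each cell }Q .
\end{equation}
Here the $\sh^Q$ are Dirichlet GFFs, independent of each other and of $\varphi$, and $\chi$ is a centered Gaussian variable of variance at most $\kappa^2$.
\end{lem}

\subsection{The cells and the boundary layer}
Write $Z^Q$ for the chaos~\eqref{e:Z} of the Dirichlet GFF on $Q$.

\begin{prop}[Cells]\label{p:cell}
Let $Q=(-\frac12,\frac12)^2$ and $F=\partial Q_N$. Suppose that $\varphi_N$ is deterministic and harmonic in $Q_N$, that $a_n+\varphi_N\ge0$, and that $\varphi_N(N\cdot)\to\varphi$ locally uniformly. Then $V^F(a_n+\varphi_N)\cap NA$ is clustered for compact $A\subset Q$.

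Every sequence of scales has a subsequence along which, for all such $\varphi_N$, the cluster process of $V^F(a_n+\varphi_N)$ converges vaguely in $Q$ to a Cox process directed by $e^{-2\varphi}\mu$. The random finite measure $\mu$ depends only on the subsequence. It a.s.\ does not charge a given Lebesgue-null set, and with $C$ absolute,
\begin{equation}\label{e:onept}
\big|\E e^{-\mu(g)}-\E e^{-Z^Q(g)}\big|\le C\|g\|_\infty\qquad\text{for all measurable }g\ge0 .
\end{equation}
\end{prop}

\begin{prop}[Boundary layer]\label{p:bdry}
Let $Q_0\subset D$ be a closed square, and contract $NQ_0$ to a root in $\G_N$. For every $b\in\R$,
$\ \lim_{\delta\downarrow0}\limsup_N\Prob\big(V_{(a_n+b)^2/2}\cap A_\delta\ne\emptyset\big)=0$.
\end{prop}

\subsection{Proof of the main theorem}
We also use the following preliminaries from Section~\ref{s:pre}: Lemmas~\ref{l:dom}, \ref{l:thin} and~\ref{l:half}.

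\begin{proof}[Proof of Theorem~\ref{t:A}]
\emph{Step 1: a priori bounds.} Let $\cQ=\{Q_0\}$, and apply Proposition~\ref{p:red} with $M_1=M_2$ large. By Lemmas~\ref{l:harm} and~\ref{l:dom}, near $\partial D$ we may replace $\varphi_N$ by a large negative constant, outside an event of small probability. Proposition~\ref{p:bdry} then gives
\begin{equation}\label{e:nobdry}
\lim_{\delta\downarrow0}\limsup_N\Prob\big(V_N(b)\cap A_\delta\neq\emptyset\big)=0 .
\end{equation}
Each point of $D$ lies in a cell of some skeleton, and the events in the definition of a clustered set have the form allowed in Proposition~\ref{p:red}. The same argument with Proposition~\ref{p:cell}, and compactness, therefore show that $V_N(b)$ is clustered. They also show that $\lim_{\delta\downarrow0}\limsup_N\Prob(V_N(b)\cap B(0,\delta N)\ne\emptyset)=0$. So along a subsequence the cluster process of $V_N(b)$ converges to a finite point process $\xi$ on $D\setminus\{0\}$.

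\emph{Step 2: void probabilities.} Let $A\subset D\setminus\{0\}$ be a finite union of closed rectangles with $\xi(\partial A)=0$ a.s. We claim that
\begin{equation}\label{e:void}
\Prob(\xi(A)=0)=\E\exp\big(-e^{-2b}Z(A)\big).
\end{equation}
Fix $\eta>0$. Take $z_*=0$ and, for small $\eps$, the largest possible $\cQ$, so that $\kappa\to0$ as $\eps\to0$. Let $Q^\eta$ be the set of points of a cell $Q$ at distance at least $\eta\eps$ from $\partial Q$, and put $A^*:=A\cap\bigcup_QQ^\eta$. Under a uniform shift of the grid, a given point lies within $\eta\eps$ of a grid line with probability at most $4\eta$. Hence for each $\eps$ we can choose the shift so that replacing $A$ by $A^*$ changes both sides of~\eqref{e:void} by $o_\eta(1)$, uniformly in $\eps$.

Pass to a further subsequence on which Lemma~\ref{l:harm} and Proposition~\ref{p:cell} apply. Note that $a_{n+\log\eps}=a_n+2\log\eps+o(1)$, and that the cells are independent given $\varphi_N$. So $\Prob(V^F(a_n+b+\varphi_N)\cap NA^*=\emptyset)$ converges to
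\[
p(b):=\E\prod_Q\E\big[e^{-\mu(g_Q)}\,\big|\,\varphi\big],
\]
where $g_Q$ is the function $\eps^4e^{-2b-2\varphi}1_{A^*}$ on $Q$, rescaled to the unit square. Apply Proposition~\ref{p:red} with $M_1=\sqrt\kappa$ and $M_2=\kappa$. It shows that all limit points of $\Prob(V_N(b)\cap NA^*=\emptyset)$ lie between $p(b-2\sqrt\kappa)-C\sqrt\kappa$ and $p(b+2\sqrt\kappa)+C\sqrt\kappa$.

If $\mu$ is replaced by the chaos of the unit square, then by scaling and~\eqref{e:GM}, $p(b)$ becomes $\E\exp(-e^{-2b-2\chi}Z(A^*))$. By~\eqref{e:onept}, this replacement changes the product by at most $C\sum_Q\|g_Q\|_\infty$. Since $e^{-2\varphi}$ is subharmonic,
\[
\sum_Q\|g_Q\|_\infty\le C_{\eta,b}\,\eps^2\sum_{Q:\,Q\cap A\neq\emptyset}\int_{Q^{\eta/2}}e^{-2\varphi}\,dx .
\]
Put $\delta=\eta\eps/4$. On $Q^{\eta/2}$ we have $\varphi+\sh^Q_\delta=\sh_\delta+\chi$. By~\eqref{e:Z}, $\delta^2\int e^{-2\sh_\delta}\to0$ in probability over compact sets. Lemma~\ref{l:half} with $Y=\sh^Q_\delta$ now shows that the last display tends to zero in probability as $\eps\to0$. Letting $\eps\to0$ and then $\eta\to0$ proves~\eqref{e:void}.

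Together,~\eqref{e:nobdry} and~\eqref{e:void} show that $Z(\{z:d(z,\partial D)<\delta\})\to0$ in probability as $\delta\to0$. Hence $Z(D)<\infty$. As $Z$ has no atoms, the support of $\xi$ is a Cox process directed by $e^{-2b}Z$.

\emph{Step 3: the full process.} By Lemma~\ref{l:couple} we may use the walk on $\wh\G_N$ with $z_*=0$. Let $V'$ be its unvisited set at the first visit to $\rho$ after real level $a_n+b$. By~\eqref{e:hit}, $V_N(b+u)\subset V'\subset V_N(b-u)$ with probability tending to one, for each $u>0$. So $V'$ is clustered, and any limit $\xi'$ of its cluster process has the support described in Step~2.

By~\eqref{e:Gxy} and Lemma~\ref{l:thin}(i), the clusters of $V'$ are subsequently covered, each at once, at asymptotically independent standard exponential times on the $s$-scale. Here root time and real time agree to leading order, by~\eqref{e:vartime}. Consequently
\[
\E(1-e^{-2u})^{\xi'(D)}=\lim_N\Prob(V_N(b+u)=\emptyset)=\E\exp\big(-e^{-2b-2u}Z(D)\big),\qquad u>0 .
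\]
So $\xi'(D)$ has the same law as the size of the support of $\xi'$. Hence $\xi'$ is simple, and is a Cox process directed by $e^{-2b}Z$. In particular the clusters are at distances of order $N$, and each contains exactly one $r_N$-local maximum of $\tau$. Marking them with their exponential times gives the asserted limit on $\ol D\times(2b,\infty]$. Since $b$ is arbitrary, the theorem follows.
\end{proof}

\subsection*{Organization of the paper}
Section~\ref{s:pre} contains preliminaries, and Section~\ref{s:key} two lemmas valid on general networks. Proposition~\ref{p:cell} is proved in Section~\ref{s:cell}, Proposition~\ref{p:red} and Lemma~\ref{l:harm} in Section~\ref{s:red}, and Proposition~\ref{p:bdry} in Section~\ref{s:bdry}. Theorem~\ref{t:B} is proved in Section~\ref{s:B}.

\section{Preliminaries}\label{s:pre}
Standard facts on discrete harmonic functions in $\Z^2$ are taken from~\cite[Chapter~6]{LL}.

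\subsection{Potential theory}
Call a vertex \emph{deep} if its distance from $\partial(ND)$ exceeds a large constant. In a Lipschitz domain, an interior cone leads from each deep vertex to a fixed compact part of $ND$. In an admissible domain, every vertex of $\G_N$ is within bounded graph distance of a deep one. Indeed, above a graph of slope less than $1$, one of the four coordinate directions leads away from the boundary at linear speed. Only boundedly many vertices are too close to $NP$ for this argument.

Following the axes of the cones gives paths of length $O(N)$ to the compact part, with each edge used $O(N)$ times. Together with the Poincar\'e inequality on squares, this yields
\begin{equation}\label{e:P}
\sum_{x\in\G_N}(u(x)-\ol u)^2\le CN^2\cE(u).
\end{equation}

A linear functional $\lambda$ satisfies $\Var\lambda(h)=\sup\{\lambda(u)^2/\cE(u):u(\rho)=0\}$. We bound this by the \emph{series law}: if $|\lambda(u)|\le\sum_i\sqrt{r_i\cE_i(u)}$ and $\sum_i\cE_i\le\cE$, then $\Var\lambda(h)\le\sum_ir_i$. The bilinear interpolation $\tilde u$ of $u$ satisfies $\frac1{2\pi}\int|\nabla\tilde u|^2\le\cE(u)$, so $\cE_i$ may be the energy of $\tilde u$ in a region.
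\begin{itemize}
\item For the difference of the two boundary averages of an annulus of logarithmic width $r$, Cauchy--Schwarz gives $r_i=r$. For a half-annulus it gives $r_i=2r$.
\item For two averages linked by a region of bounded shape, the trace and Poincar\'e inequalities give $r_i=O(1)$.
\end{itemize}
A chain of $O(n)$ discs along a cone shows that $R(0,x)\le Cn$ for deep $x$. On $\wh\G_N$, the root is joined to a macroscopic disc by $O(\log n)$ scales. Hence, using also~\eqref{e:P},
\begin{equation}\label{e:Gxx}
\max_xG(x,x)\le Cn,\qquad\Var\ol h\le C\log n,\qquad G(x,x)\le n+C\log n,
\end{equation}
the last for $x/N$ in a compact subset of $D$. In particular
\begin{equation}\label{e:hit}
\E_x\tau_\rho=|\wh\G_N|\Cov(h(x),\ol h)=o(nN^2)\quad\text{uniformly in }x .
\end{equation}
Subtract from $G(\cdot,y)$ the Green function of a macroscopic disc around $y$. The difference is nonnegative, harmonic in the disc, and $O(\log n)$ at $y$. Harnack's inequality and the maximum principle then give, on compact subsets of $D\setminus\{z_*\}$,
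\begin{equation}\label{e:Gxy}
G(x,y)=\log\frac N{|x-y|\vee1}+O(\log n).
\end{equation}
Finally, $\Var\psi(x)=G(x,x)-G_U(x,x)$. By~\eqref{e:Gxx} this is $O(\log n)$ if $d(x,F)\ge N/n$ and $x/N$ lies in a compact neighbourhood of the skeleton. Outside that neighbourhood, $\psi(x)$ is a convex combination of such values. Thus
\begin{equation}\label{e:psi}
\Var\psi(x)\le C\log n\ \text{ if }d(x,F)\ge N/n,\qquad\E\,\ol{\psi^2}\le C\log n .
\end{equation}

\subsection{Random walk preliminaries}
By the second Ray--Knight theorem~\cite{EKMRS}, with $h$ independent of $\ell_t$ and $t=a^2/2$,
\begin{equation}\label{e:RK}
\ell_t+\tfrac12h^2\overset d=\tfrac12(a+h)^2 .
\end{equation}
The variable $\ell_t(x)$ is a sum of a Poisson$(t/G(x,x))$ number of exponentials with mean $G(x,x)$. So Chernoff's bound gives
\begin{equation}\label{e:low}
\Prob(\ell_t(x)\le w)\le\exp\big(-(\sqrt t-\sqrt w)^2/G(x,x)\big),\qquad0\le w\le t .
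\end{equation}
The process $t\mapsto\ol{\ell_t}$ has independent increments, and
\begin{equation}\label{e:vartime}
\E\,\ol{\ell_t}=t,\qquad\Var\ol{\ell_t}=2t\Var\ol h .
\end{equation}
Let $\beta(a):=(2\ol{\ell_{a^2/2}})^{1/2}$ be the real level at level $a$, and let $J:=[a_n-\log n,a_n+\log n]$. Suppose that $\Var\ol h\le C\log n$. Kolmogorov's inequality on $J$ then gives a variable $\zeta$ with $\E\zeta^2=\Var\ol h$ and
\begin{equation}\label{e:clock}
\sup_{a\in J}|\beta(a)-a-\zeta|\to0\quad\text{in probability.}
\end{equation}

For $v\ge0$, let $G^v_U=(G_U^{-1}+v)^{-1}$ and $H^v(x,y):=\sum_{x',y'\in U}c_{xx'}G^v_U(x',y')c_{y'y}$. Write $\langle v,\omega\rangle$ for the integral of $v$ over the time which $\omega$ spends in $U$. Then
\begin{equation}\label{e:lap}
\int(1-e^{-\langle v,\omega\rangle})\,d\nu_f=\tfrac12f^{\mathsf T}(H^0-H^v)f=\tfrac12f_U^{\mathsf T}v(I+G_Uv)^{-1}f_U .
\end{equation}
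So the occupation field of the Poisson process has mean $f(x)^2/2$ and covariance $f(x)f(y)G_U(x,y)$. Also $\nu_f(\text{visit }S)=\frac12f_S^{\mathsf T}G_S^{-1}f_S$, where $G_S$ is the restriction of $G_U$ to $S\times S$.

\begin{lem}\label{l:dom}
Let $\Sigma\subset U\setminus A$ separate $A\subset U$ from $F$, with $\Prob_z(\tau_F<\tau_A)\ge c_0$ on $\Sigma$. Let $\varphi$ be harmonic in $U$, with $|\varphi|\le M$ on $\Sigma$ and $a+\varphi\ge0$. Put $a_0:=a-2M/c_0$ and assume $a_0\ge0$. Keep only the part of each excursion between its first and last visits to $A$. Then the Poisson process with data $a+\varphi$ is the sum of the one with data $a_0$ and an independent Poisson process.
\end{lem}

\begin{proof}
Put $u_f(z):=\E_z[f(X_{\tau_F});\tau_F<\tau_A]$ and $m_f(x):=\sum_zc_{xz}u_f(z)$ for $x\in A$. By reversibility, the intensity of a retained path from $x$ to $y$ is $m_f(x)m_f(y)$ times a weight not depending on $f$. We have $u_\varphi(z)=\varphi(z)-\E_z[\varphi(X_{\tau_A});\tau_A<\tau_F]$, and $|\varphi|\le M$ on $A$ by the maximum principle. So $|u_\varphi|\le(2M/c_0)u_1$ on $\Sigma$. Both sides vanish on $A$, so this also holds between $A$ and $\Sigma$. Hence $m_{a+\varphi}\ge m_{a_0}$.
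\end{proof}

We apply this to macroscopic sets in which $\Sigma$ is connected to $F$ away from $A$ and from $\partial(ND)$. The invariance principle then bounds $c_0$ from below.

\begin{lem}\label{l:thin}
Let $S_N$ be deterministic and clustered. Suppose that the relevant Green function on $S_N$ equals $n+o(n)$ within clusters and $o(n)$ between them.
\begin{enumerate}
\item[(i)] Divided by $n$, the root times at which the points of $S_N$ are hit converge in law to standard exponentials. These are equal within a cluster and independent between clusters.
\item[(ii)] In Lemma~\ref{l:dom}, let $U=Q_N$, let $S_N\subset A$ stay at distance of order $N$ from $F$, and let $a_0\sim2n$. Suppose that $g:=a+\varphi-a_0$ converges locally uniformly after rescaling. Then the additional process asymptotically misses the clusters independently, each with probability $e^{-2g}$, and covers the others entirely.
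\end{enumerate}
\end{lem}

\begin{proof}
Let $S\subset S_N$. The equilibrium measure $e_S=G_S^{-1}1$ is nonnegative. So the equations $G_Se_S=1$ show that it gives mass $(1+o(1))/n$ to each cluster which meets $S$. In (i), $S$ is missed during root time $sn$ with probability $\exp(-sn\,e_S(S))$. In (ii), it is missed with probability
\[
\exp\big(-a_0e_S(g)-\tfrac12g_S^{\mathsf T}G_S^{-1}g_S\big).
\]
The quadratic form is the least energy of a function equal to $g$ on $S$ and to $0$ on $F$. It tends to zero, as logarithmic cutoffs of radius $\sqrt N$ around the clusters show. Both claims follow by inclusion--exclusion, using in (i) also the independence of increments.
\end{proof}

\subsection{Gaussian preliminaries}
Let $X,Y$ be centered Gaussian vectors with $\Var(X_i-X_j)\le\Var(Y_i-Y_j)$ and $\Var X_i\le\Var Y_i$. Gaussian interpolation, as in the proof of the Sudakov--Fernique inequality~\cite{Cha}, gives for $b\in\R$ and $\beta>0$
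\begin{equation}\label{e:SF}
\E\log\Big(1+\sum_ie^{\beta(X_i-b)}\Big)\le\E\log\Big(1+\sum_ie^{\beta(Y_i-b)}\Big).
\end{equation}
Letting $\beta\to\infty$ gives $\E(\max X-b)^+\le\E(\max Y-b)^+$.

We use two facts on branching random walks with centered Gaussian steps. For the $4$-ary walk with step variance $\log2$, let $M_l$ be the maximum in generation $l/\log2$. The standard tail bound (see~\cite{Aid}) gives
\begin{equation}\label{e:brw4}
\sup_l\E\exp\big(\beta(M_l-2l+\tfrac34\log(1+l))\big)<\infty,\qquad0<\beta<2 .
\end{equation}
For the binary walk with step variance $2\log2$, let $(S_I)$ be generation $k/\log2$. By Hu and Shi~\cite[Theorem~1.6]{HS}, for $\beta>1$ and $0<\gamma<1$,
\begin{equation}\label{e:HS}
\E\Big(\sum_Ie^{\beta(S_I-2k)}\Big)^{\gamma/\beta}=k^{-3\gamma/2+o(1)} .
\end{equation}

For a Dirichlet GFF the limit~\eqref{e:Z} exists, has no atoms, has full support, and a.s.\ does not charge a given null set~\cite{DRSV,HRV,Pow}. It is a universal multiple of the measure which governs the extremes of the discrete GFF~\cite{BL,Pow}. Adding a harmonic function $\varphi$ to the field multiplies the measure by $e^{-2\varphi}$, so it also exists for the Neumann field. Dilating the domain by $\eps$ multiplies it by $\eps^4$. The mass of a square compactly contained in the domain exceeds $t$ with probability at most $C/t$~\cite{Won}.

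\begin{lem}\label{l:half}
Let $Y$ be a measurable centered Gaussian field, independent of a random finite measure $m$. Then $\Prob(m(E)>t)\le3\,\Prob(\int_Ee^{-2Y}dm>t/4)$.
\end{lem}

\begin{proof}
Given $m$, the variable $m(E\cap\{Y\le0\})$ is at most $m(E)$ and has mean at least $m(E)/2$. So it is at least $m(E)/4$ with probability at least $1/3$.
\end{proof}

By the Gibbs--Markov decomposition, applying the lemma to increasing compact sets gives
\begin{equation}\label{e:mono}
\Prob(Z^{D'}(E)>t)\le3\,\Prob(Z^{D''}(E)>t/4),\qquad E\subset D'\subset D''.
\end{equation}
In particular $\Prob(Z^Q(Q)>t)\le C/t$.

\section{Two key lemmas}\label{s:key}

\subsection{Cox Lemma}
Let $\rho\in F$, and let $\Gamma$ be the occupation field of the loops which visit $F$ in the loop soup of intensity $1/2$ killed at $\rho$. We only need its Laplace transform~\cite{LJ},
\[
\E e^{-\langle v,\Gamma\rangle}=\big(\det(I+G_Uv)/\det(I+Gv)\big)^{1/2}.
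\]
With $\psi$ the harmonic extension of $h|_F$, it gives
\begin{equation}\label{e:Gam}
\E\Gamma(x)=\tfrac12\Var\psi(x),\qquad\Prob(\Gamma(x)>0)\le\Var\psi(x)/G(x,x).
\end{equation}
Given $\psi$, let $\Lambda$ equal $\frac12(a+\psi)^2$ on $F$. On $U$ let it be the occupation field of a Poisson process of intensity $\nu_{(a+\psi)^+}$.

\begin{lem}[Cox Lemma]\label{l:cox}
Suppose that $F$ is connected by edges of conductance at least $1/(2\pi)$, that $|F|\le CN$, that $G(x,x)\le n+o(n)$ on $F$, and that $a=2n+o(n)$. Let $\Gamma$ be independent of the walk. Then the total variation distance between $\ell_{a^2/2}+\Gamma$ and $\Lambda$ is $O(e^{-cn})$.
\end{lem}

\begin{proof}
Put $\phi:=(a+h)|_F$. In~\eqref{e:RK}, condition on $\phi$ and integrate out the independent field with covariance $G_U$. The determinants cancel against those of $\Gamma$, and the second equality in~\eqref{e:lap} gives
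\[
\E e^{-\langle v,\ell_{a^2/2}+\Gamma\rangle}=\E\exp\Big(-\tfrac12\sum_Fv\phi^2+\tfrac12\phi^{\mathsf T}(H^v-H^0)\phi\Big).
\]
Write $\phi=\sigma f$, with $f=|\phi|$ and $\sigma_\rho=1$. Let $\langle\cdot\rangle$ be the Ising measure with couplings $c_{xy}f_xf_y$ on the edges within $F$. Given $f$, the law of $\sigma$ is this measure weighted by $\exp(\frac12\phi^{\mathsf T}H^0\phi)$. The exponential formula for the Poisson process of intensity $\nu_f$, whose expectation we denote by $\E_f$, therefore gives
\[
\E\big[e^{\frac12\phi^{\mathsf T}(H^v-H^0)\phi}\,\big|\,f\big]
=\frac{\langle e^{\frac12\phi^{\mathsf T}H^v\phi}\rangle}{\langle e^{\frac12\phi^{\mathsf T}H^0\phi}\rangle}
=\frac{\E_f\big[w\prod_\omega e^{-\langle v,\omega\rangle}\big]}{\E_f[w]},\qquad
w:=\Big\langle\prod_\omega\sigma_{\omega^-}\sigma_{\omega^+}\Big\rangle .
\]
Here $\omega^\pm$ are the endpoints of $\omega$. By Griffiths' inequalities, $0\le w\le1$ and $\langle\sigma_x\sigma_y\rangle\ge\tanh(c_{xy}f_xf_y)$.

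So $\ell_{a^2/2}+\Gamma$ is obtained by sampling $f$, and then the Poisson process weighted by $w$. Moreover $1-w\le2\sum e^{-2c_{xy}f_xf_y}$, the sum being over a spanning tree of $F$. A union bound gives
\begin{equation}\label{e:Fmax}
\Prob\big(\max_F|h|>1.5n\big)\le CNe^{-1.1n}.
\end{equation}
Outside this event, $f=\phi\ge0.4n$ and $1-w\le CNe^{-cn^2}$.
\end{proof}

\subsection{Covering Lemma}
The next lemma turns an upper bound on the maximum of $h$ into a sharp upper bound on the cover time. It uses no geometry.

\begin{lem}[Covering Lemma]\label{l:cover}
Fix $C_0$. Let $A$ be a subset of a rooted network on which $n/C_0\le G(x,x)\le\sigma^2\le C_0n$. Put $t=a^2/2$, $u=\frac12\sigma^2\log n$ and $\mathcal N:=|\{x\in A:h(x)\ge a-1\}|$. Then, uniformly as $n\to\infty$,
\begin{align}
\Prob(V_t\cap A\neq\emptyset)&\le C\sqrt n\,\Prob(\mathcal N\ge1),\label{e:naive}\\
\Prob(V_{t+u}\cap A\ne\emptyset)&\le C\,\Prob(\mathcal N\ge1)+C\sqrt n\,\Prob(\mathcal N\ge n^{C_0})+o(1).\label{e:cover}
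\end{align}
\end{lem}

\begin{proof}
Let $W:=V_t\cap A$, and let $h$ be independent of $W$. By~\eqref{e:RK} and symmetry, $\mathcal N':=|\{x\in W:|h(x)|\le1\}|$ is stochastically dominated by $\mathcal N$. Given $W$, we have $\mathcal N'\le|W|$ and $\E\mathcal N'\ge c|W|/\sqrt n$. So $\mathcal N'\ge c|W|/(2\sqrt n)$ with probability at least $c/(2\sqrt n)$. This proves~\eqref{e:naive}. It also bounds $\Prob(|W|>n^{C_0+1})$ by the second term of~\eqref{e:cover}.

By the Markov property, it remains to show for deterministic $W$ with $|W|\le n^{C_0+1}$ that
\[
\Prob(V_u\cap W\ne\emptyset)\le Cq+o(1),\qquad q:=\Prob(\exists x\in W:|h(x)|\le1).
\]
Balls below are taken in $W$, in the metric $R$. Let $k:=n/\log^3n$ and $m:=\lfloor n^{0.4}\rfloor$, and let $\eps$ be a small constant. Choose a maximal $k$-separated set $W'\subset W$. Then choose a maximal $S\subset W'$ which has at most $m$ points in every ball of radius $\eps n$.

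The conditional variance of $h(y)$ given $h(x)$ is $R(y,\{x,\rho\})\ge\frac12(R(x,y)\wedge G(y,y))$. Hence
\[
\Prob(|h(x)|\le1,\ |h(y)|\le1)\le C\big(n(R(x,y)\wedge n)\big)^{-1/2}.
\]
Take any $M\le\sqrt n$ points of $S$, and count those with $|h|\le1$. The mean is at least $cM/\sqrt n$. The second moment is at most
\[
\frac{CM}{\sqrt n}\Big(1+\frac m{\sqrt k}+\frac M{\sqrt{\eps n}}\Big)\le\frac{C_\eps M}{\sqrt n}.
\]
Thus $q\ge c_\eps M/\sqrt n$. Either $q\ge c_\eps/2$, and there is nothing to prove, or $|S|\le\min(C_\eps q,1)\sqrt n$.

By maximality, each point of $W'\setminus S$ lies in a ball of radius $\eps n$ which contains $m$ points of $S$. A maximal disjoint family of such balls has at most $2n^{0.1}$ members. So $W$ is covered by $|S|$ balls of radius $k$ and at most $2n^{0.1}$ balls of radius $4\eps n$.

Consider a ball of radius $r$ around $x$, and put $w:=(C_0+2)r\log n$. A point $y$ is missed while local time $w$ accumulates at $x$ with probability $e^{-w/R(x,y)}$. By~\eqref{e:low}, the ball therefore meets $V_u$ with probability at most
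\[
e^{-(u-2\sqrt{uw})/\sigma^2}+|W|e^{-w/r}\le n^{-1/2+C\sqrt{r/n}}+n^{-1}.
\]
This is at most $2n^{-1/2}$ for $r=k$. It is at most $n^{-0.4}$ for $r=4\eps n$, if $\eps$ is small. Summing over the balls completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{p:cell} (Cells)}\label{s:cell}

\subsection{Input from the wired case}
In this section $D'$ is a simply connected polygon, and the root is the wired boundary of $D'_N$. For a nonzero random finite measure $\mu$ of total mass $\|\mu\|$, let $\Pi(\mu)$ be the law of a pair $(S,X)$ with
\[
\Prob(S\le s,\ X\in dx)=\E\big[e^{-e^{-s}\|\mu\|}\mu(dx)/\|\mu\|\big].
\]
In our normalization, the main result of~\cite[Section~1.1]{LS26} reads as follows. In real time, the cover time, centered as in $s_x$, and the rescaled last visited vertex converge jointly in law to
\begin{equation}\label{e:LS}
\Pi\big(e^{2\ol\sh}Z^{D'}\big).
\end{equation}
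Here $\ol\sh$ is distributed as the average of the Dirichlet GFF over $D'$. Its coupling with $Z^{D'}$ will not matter.

We also use Theorems~2.3, 2.4 and~5.1 of~\cite{LS24}. At root time $(\sqrt2n-\frac3{4\sqrt2}\log n)^2$, with probability tending to one, all unvisited vertices are at distance at least $N/n^2$ from the boundary. For each $\delta>0$ there is $r$ such that, for large $N$ and with probability at least $1-\delta$, they split into three parts:
\begin{itemize}
\item at most $r\sqrt n$ vertices, no two at a distance between $r$ and $N^{1-o(1)}$;
\item at most $\delta\sqrt n$ well separated groups of diameter $e^{o(\sqrt n)}$;
\item $o(\sqrt n)$ other vertices.
\end{itemize}
During a further root time $\frac12n\log n+O(n)$, the second part is covered with probability $1-O(\delta)-o(1)$, and each vertex survives with probability $O(n^{-1/2})$. Hence, for each $b$, the unvisited set at level $a_n+b$ is clustered, and Lemma~\ref{l:thin} applies to it.

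\subsection{Subsequential limits}
Pass to a subsequence along which the cluster processes at levels $a_n-j$, $j\in\mathbb N$, converge on $\ol{D'}$. By Lemma~\ref{l:thin}(i), each limit is the $e^{-2}$-thinning of the next. A point process which is a $p$-thinning for arbitrarily small $p$ is a Cox process, and thinning is injective on laws~\cite{Kal}. So there is a random finite measure $\mu^{D'}$ such that the limit at level $a_n+b$ is directed by $e^{-2b}\mu^{D'}$.

This measure is nonzero, by the tightness of the cover time in~\cite{LS24}. By Lemma~\ref{l:thin}(i), the cover time in \emph{root} time and the last vertex converge to $\Pi(\mu^{D'})$.

Take $D'=Q$, and let $\mu$ be the restriction of $\mu^Q$ to the open square. Lemmas~\ref{l:dom} and~\ref{l:thin}(ii) give the clustering and the convergence to a Cox process directed by $e^{-2\varphi}\mu$. We claim that
\begin{equation}\label{e:Pi}
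\Pi(\mu)=\Pi(Z^Q).
\end{equation}
Assuming this, differentiation in $s$ gives $\E[\mu(dx)e^{-\lambda\|\mu\|}]=\E[Z^Q(dx)e^{-\lambda\|Z^Q\|}]$ for all $\lambda>0$. Also $\|\mu\|$ and $\|Z^Q\|$ have the same law. In particular $\mu$ does not charge a given null set.

Let $\lambda=\|g\|_\infty$, and obtain the Cox process directed by $g\mu$ by thinning the one directed by $\lambda\mu$. Distinguishing whether the latter has one point or more, we get
\[
0\le1-\E e^{-\mu(g)}-\E\big[\mu(g)e^{-\lambda\|\mu\|}\big]\le\E\big[1\wedge\lambda^2\|\mu\|^2\big]\le C\lambda ,
\]
by the tail bound after~\eqref{e:mono}. The same holds for $Z^Q$, which proves~\eqref{e:onept}.

\subsection{Proof of \eqref{e:Pi}}
We attach to $Q$ a thin tube of large area, which makes real time and root time agree. For $1/w\in\mathbb N$ large, let
\[
D^w:=Q\cup\big((0,w^{-2})\times(-\tfrac12,-\tfrac12+w)\big),
\]
and take a subsequence along which all $\mu^w:=\mu^{D^w}$ exist. The vertical sections of $D^w$ have length at most $1$, and its area is of order $1/w$. So the discrete and continuum field averages have variance $O(w)$. By~\eqref{e:clock} and~\eqref{e:LS}, $\Pi(\mu^w)$ and $\Pi(Z^{D^w})$ are asymptotically equal as $w\to0$.

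Next, $Z^{D^w}\Rightarrow Z^Q$ as finite measures. On compact subsets of $Q$ the two fields differ by a harmonic function which tends to zero. For the remaining mass use~\eqref{e:mono}, with $D''$ the half-plane above $Q$'s bottom side. There, by scaling, the mass of a Whitney square of side $r$ has $0.9$-th moment $Cr^{3.6}$. By subadditivity, the mass of $Q$ is finite, and the mass of the tube has $0.9$-th moment $O(w^{-2}w^{2.6})\to0$.

Hence $\Pi(\mu^w)\to\Pi(Z^Q)$. In particular $\|\mu^w\|$ is tight, and for small $w$ the mass of $\mu^w$ outside a large compact subset of $Q$ is small in probability.

Finally, apply Lemma~\ref{l:cox} in $D^w_N$. Let $F$ consist of the root and the column of vertices which separates $Q_N$ from the tube. By~\eqref{e:Gam}, $\Gamma$ vanishes with probability $1-o(1)$ on the boundedly many unvisited vertices in a compact part of $Q$. So $\mu^w|_Q$ has the law of $e^{-2\varphi_w}\mu$, where $\varphi_w$ is an independent harmonic function which tends to zero locally uniformly as $w\to0$. Thus $\mu^w\Rightarrow\mu$, and~\eqref{e:Pi} follows.\qed

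\section{Proofs of Proposition~\ref{p:red} (Reduction) and Lemma~\ref{l:harm}}\label{s:red}

Let $K'$ be the disc of radius $Nn^{-2}$ around $Nz_*$.

\begin{lem}\label{l:couple}
The walk on $\G_N$ started in $K$ and the walk on $\wh\G_N$ started at $\rho$ can be coupled so that the following holds with probability tending to one. Up to real level $a_n+\log n$, they make the same steps from each exit from $K'$ to the next visit to $K$, and their clocks differ by $o(N^2)$.
\end{lem}

\begin{proof}
The exit distributions of $K'$ from any two points of $K$ differ by $O(n^{-3})$ in total variation. By the last exit decomposition, the exit distribution from $\rho$ is their mixture under the normalized equilibrium measure of $K$ in $K'$. So we can couple the first $n^{2.5}$ passages from $K'^c$ to $K$, with failure probability $O(n^{-1/2})$.

Excursions from $\rho$ which leave $K'$ occur at a bounded rate in root time. By~\eqref{e:clock}, only $O(n^2)$ passages are therefore needed. The pieces from $K$ to $K'^c$ have total expected duration $O(n^{2.5}N^2n^{-4}\log n)$ for either walk.
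\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:red}]
We prove the first inequality. If $z_*\ne0$, the walk first reaches $K$ in time $o(nN^2)$, by~\eqref{e:hit}, and this initial piece only shrinks the unvisited set. By Lemma~\ref{l:couple} it is thus enough to treat the unvisited set $\wh V$ of the contracted walk, at real level $b':=a_n+b-M_2/2$.

Put $I:=[b'-M_1,b']$. By~\eqref{e:Gxx} and~\eqref{e:clock}, the set $\{a\in J:\beta(a)\in I\}$ has length $M_1+o(1)$ in probability. For each such $a$, $\wh V\in\cB$ implies $V_{a^2/2}\in\cB$. Hence
\begin{equation}\label{e:avg}
M_1\Prob(\wh V\in\cB)\le\int_J\Prob\big(V_{a^2/2}\in\cB,\ \beta(a)\in I\big)\,da+o(1).
\end{equation}
Since $|J|=2\log n$, for each $a$ we may discard events of probability $O(n^{-1/3})$.

Use Lemma~\ref{l:cox} to couple $\ell_{a^2/2}+\Gamma=\Lambda$. On $NA$ we have $G(x,x)\ge cn$. So by~\eqref{e:psi} and~\eqref{e:Gam}, a given member of $\mathcal S_N$ meets $\{\Gamma>0\}$ with probability $O(\log n/n)$. As $\Gamma$ is independent of the walk, we may replace $V_{a^2/2}$ by $V^F(a+\psi)$. By the same bounds and~\eqref{e:Fmax}, we may also assume that
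\[
\ol\Gamma\le\sqrt n,\qquad\ol{\psi^2}\le\sqrt n,\qquad0.4n\le a+\psi\le4n .
\]
Then $\beta(a)\in I$ implies that $\beta':=(2\ol\Lambda)^{1/2}$ is within $o(1)$ of $I$.

Write $a+\psi=\theta+\varphi_N$, where $\theta:=a+\ol\psi$. By the remark after~\eqref{e:lap}, given $\psi$ the variable $\beta'^2$ has mean $\theta^2+O(\sqrt n)$ and variance at most $Cn^2\kappa^2$. Suppose that $\theta$ is at distance $y\ge M_2/2$ from $I$. Then by Chebyshev's inequality, $\beta'$ is within $o(1)$ of $I$ with conditional probability at most $C\kappa^2/y^2$.

For fixed $\psi$, change variables from $a$ to $\theta$. The integral in~\eqref{e:avg} is then at most
\[
\int_{b'-M_1-M_2/2}^{b'+M_2/2}\Prob\big(V^F(\theta+\varphi_N)\in\cB\big)\,d\theta+\frac{C\kappa^2}{M_2}+o(1).
\]
The integrand is decreasing in $\theta$, which gives the claim. For the second inequality take $b':=a_n+b+M_2/2$ and $I:=[b',b'+M_1]$, and argue in the same way with the complement of $\cB$.
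\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:harm}]
We have $\sum_{x,y}G_U(x,y)=\sup(\sum u)^2/\cE(u)$ over $u$ supported in $U$, and this is additive over the components of $U$. The squares contribute $O(\eps^2N^4)$. A function supported in the remaining part $U_0$ vanishes on a fixed fraction of the vertices. So by~\eqref{e:P}, $U_0$ contributes $O(|U_0|N^2)$. This gives the bound on $\kappa$. The bound on $\max_F|\varphi_N|$ follows from~\eqref{e:Fmax} and~\eqref{e:psi}.

Let $y$ be at distance of order $N$ from $F$ and from the boundary. Averaging exit distributions of concentric discs writes $\psi(y)$ as an average of $\psi$ with weights $O(N^{-2})$. Since $\psi$ is a conditional expectation of $h$,~\eqref{e:P} gives $\Var\varphi_N(y)\le C$. The same averaging and the gradient estimate for harmonic functions give local uniform tightness. The maximum principle extends the bound up to $\partial D$.

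Put $h^U:=h-\psi$. Then $\varphi_N+h^U=(h-\ol h)+\ol{h^U}$, with $\Var\ol{h^U}\le\kappa^2$. On the cells $h^U$ converges to independent Dirichlet GFFs. So~\eqref{e:GM} follows, along a subsequence, once we show that $h-\ol h$ converges to $\sh$.

For $g\in C_c^\infty(D)$, the variance of $N^{-2}\sum_x(h(x)-\ol h)g(x/N)$ equals
\[
\sup_u\Big\{2N^{-2}\sum_x(u(x)-\ol u)g(x/N)-\cE(u)\Big\},
\]
taken over $u$ constant on $K$. The variance of $\int\sh g$ is the analogous supremum over $H^1(D)$, with energy $\frac1{2\pi}\int|\nabla u|^2$. Smooth functions which are constant near $z_*$ are dense in $H^1(D)$, and restricting them to the lattice gives the lower bound. By~\eqref{e:P}, the maximizers with $\ol u=0$ have bounded energy and bounded mean square. Their interpolations therefore have weak limits in $H^1_{\rm loc}(D)$, which lie in $H^1(D)$ and have integral zero. Lower semicontinuity of the energy gives the upper bound.
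\end{proof}

\section{Proof of Proposition~\ref{p:bdry} (Boundary layer)}\label{s:bdry}
In this section the network is $\G_N$ rooted at $NQ_0$. We compare $h$ near the boundary with a branching random walk, and then apply the Covering Lemma.

\subsection{Patches}
A \emph{patch of scale $m$} is a set $\Omega\cap B(z_0,N')\subset ND$ with $N'\asymp Ne^{-m}$. Here $\Omega$ is a rotated region above an $L$-Lipschitz graph, and $z_0\in\partial\Omega$. We take $\Omega$ either from a boundary chart, or to be a half-plane when the disc is at distance of order $N'$ from the boundary. The \emph{core} of the patch is the set of vertices in $\Omega\cap B(z_0,c_1N')$.

By admissibility, there are $O(1)$ patches for each integer $m\le n-C$ whose cores cover $\G_N$, except for $O(1)$ vertices near $NP$. These exceptional vertices have $G(x,x)\le Cn$. By~\eqref{e:low} they are visited in time with probability tending to one, and we ignore them.

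Fix a patch, rotate it so that the vertical is $i$, and put $n':=n-m$. The interpolation $\tilde u$ is defined on $(\Omega+5i)\cap B(z_0,N'/2)$. Let $\Phi:\HH\to\Omega+5i$ be conformal, with $\Phi(\infty)=\infty$ and $\Phi(\frac12)=z_0+5i$. Then $|\arg\Phi'|\le\arctan L$~\cite{Ken}, and $\Phi$ is quasisymmetric with distortion depending only on $L$~\cite{AIM}. So for small $c_1$ we can scale $\Phi$ so that:
\begin{itemize}
\item $|\Phi'(3i)|\asymp N'$ and $\Phi(\HH\cap B(0,20))\subset B(z_0,N'/2)$;
\item $z_x:=\Phi^{-1}(x+C_1i)\in(0,1)\times(0,2)$ for all $x$ in the core, where $C_1$ is a large constant.
\end{itemize}

For a dyadic interval $I\subset[0,1)$ of length $e^{-k}$, let $Q_I:=I\times(|I|,2|I|]$, with center $z_I$. Put
\[
g_I:=\log\Big|\frac{\Phi'(z_I)}{\Phi'(3i)}\Big|,\qquad l_I:=\log\big(|I||\Phi'(z_I)|\big)=n'-k+g_I+O(1).
\]
\emph{Layer} $k$ consists of the core vertices $x$ with $z_x\in Q_I$ for some $I$ of length $e^{-k}$. For such $I$, Koebe's theorem gives $l_I\ge1$.

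Since $L<1$, we can fix $p\in(2,3)$ with $p\arctan L<\pi/2$. Then $|\Phi'|^p\asymp\operatorname{Re}(\Phi'^p)$, which is a positive harmonic function. Harnack's inequality and the Poisson formula give
\begin{equation}\label{e:g}
|g_I|\le k/2+C,\qquad\sum_{|I|=e^{-k}}e^{-k}e^{pg_I}\le C .
\end{equation}
This is the essential use of $L<1$. In particular only layers $k\le2n+C$ are nonempty.

Let $h_*$ be the average of $\tilde h\circ\Phi$ over $B(3i,1)$. A chain of $O(1+m)$ discs to $NQ_0$ shows that $\Var h_*\le C(1+m)$. Hence, for $y\ge0$,
\begin{equation}\label{e:ref}
\Prob\big(h_*>m+y\text{ for some patch}\big)\le Ce^{-cy}.
\end{equation}

\subsection{Comparison with a tree}
\begin{lem}\label{l:res}
Let $x,y$ be in layer $k$, with $z_x\in Q_I$ and $z_y\in Q_{I'}$. Put $\Delta=|z_x-z_y|$ and $r_I=|I|e^{-l_I}$. Then
\[
\Var(h(x)-h_*)\le l_I+2k+C,\qquad R(x,y)\le l_I+l_{I'}+4\log_+(\Delta/|I|)+C .
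\]
If $I=I'$, then also $R(x,y)\le2\log_+(\Delta/r_I)+C$.
\end{lem}

\begin{proof}
Vertices of the core at bounded distance are at bounded graph distance, so we may assume that $|x-y|$ is large. Apply the series law to $\tilde u\circ\Phi$, using the conformal invariance of the energy. Take the annulus and the half-annulus
\[
\{Cr_I<|z-z_x|<(\Delta\wedge|I|)/C\},\qquad\{z\in\HH:\ C|I|<|z-\operatorname{Re}z_x|<\Delta/C\},
\]
and the same two regions for $y$, omitting those which are empty. For large $C$ they are disjoint. Those of $x$ contribute at most $\log_+((\Delta\wedge|I|)/r_I)+2\log_+(\Delta/|I|)$, and similarly for $y$.

Let $\cE'$ be $\cE(u)$ minus the energy in these regions. Consecutive boundary circles are linked by regions of bounded shape in their complement. So their averages differ by at most $C\sqrt{\cE'}$.

By quasisymmetry, the image of the innermost circle around $z_x$ is at bounded distance from $x$. For large $C$, the images of the four regions also stay away from the bounded path which joins $x$ to a vertex near $x+C_1i$. So $u(x)$ differs from the innermost average by at most $C\sqrt{\cE'}$, and likewise for $y$. This proves the bounds on $R$. For $h(x)-h_*$, use only the regions of $x$, with $\Delta=1$.
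\end{proof}

Define a Gaussian field $Y$ on layer $k$ as follows. Run the binary walk of~\eqref{e:HS} along the dyadic intervals, down to the values $S_I$. From each $I$ continue with the $4$-ary walk of~\eqref{e:brw4} along the dyadic subsquares of $Q_I$, for $\lceil l_I/\log2\rceil+C_2$ generations. Let $Y(x)$ be the value at the leaf which contains $z_x$.

Distinct points $z_x$ in $Q_I$ are at distance at least $cr_I$. Two points in a common dyadic square, or above a common dyadic interval, are at distance at most twice its length. So for large $C_2$, Lemma~\ref{l:res} shows that~\eqref{e:SF} applies with $X=h-h_*$ and this $Y$.

\begin{lem}\label{l:max}
Let $\gamma=0.99$. For every patch, layer $k$ and $\lambda\in\R$,
\[
\Prob\Big(\max_{\text{\rm layer }k}(h-h_*)\ge2n'-\lambda\Big)\le Ce^{\gamma\lambda}(1+k)^{-1.48}(1+|n'-k|)^{-3\gamma/4}e^{-c(k-n')^+}.
\]
Moreover, there is $C_0$ such that $\Prob\big(|\{x:h(x)\ge2n-2\log n\}|\ge n^{C_0}\big)\le C/n$.
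\end{lem}

\begin{proof}
Fix $\beta\in(1,p/2)$. By~\eqref{e:brw4},
\[
e^{\beta(\max Y-2n')}\le\sum_Iw_Ie^{\beta(S_I-2k)},
\]
with weights $w_I$ independent of $S$ and $\E w_I\le Ce^{2\beta g_I}(1+l_I)^{-3\beta/4}$. We set $w_I=0$ if $Q_I$ contains no $z_x$.

For the other $I$ we have $1+|n'-k|\le C(1+l_I)(1+|g_I|)$ and $g_I\ge k-n'-C$. Since $2\beta<p$,~\eqref{e:g} gives
\[
\ol w:=e^{-k}\sum_I\E w_I\le C(1+|n'-k|)^{-3\beta/4}e^{-c(k-n')^+}.
\]
The law of $S$ is invariant under the automorphisms of the binary tree, which act transitively on the $I$. Average over them and over the weights. By concavity,
\[
\E e^{\gamma(\max Y-2n')}\le\ol w^{\,\gamma/\beta}\,\E\Big(\sum_Ie^{\beta(S_I-2k)}\Big)^{\gamma/\beta}.
\]
The first claim follows from~\eqref{e:HS} and from
\[
\Prob(\max X\ge b+1)\le\E(\max Y-b)^+\le C\,\E e^{\gamma(\max Y-b)} .
\]

For the second claim use~\eqref{e:SF} with $\beta=2$, together with $\log(1+t)\le C\sqrt t$. Subadditivity, Jensen's inequality and~\eqref{e:g} give
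\[
\E\log\Big(1+\sum_xe^{2(X(x)-b)}\Big)\le Ce^{-b}\sum_I\E[e^{S_I}]\,e^{2l_I}\le Ce^{2n'-b}\sum_Ie^{-k+2g_I}\le Ce^{2n'-b}.
\]
Take $b=2n'+3\log n$, sum over the $O(n^2)$ pairs of a patch and a layer, and use~\eqref{e:ref} with $y=C\log n$. With probability $1-O(1/n)$ we get $\sum_xe^{2h(x)}\le n^Ce^{4n}$, which implies the claim.
\end{proof}

\subsection{Conclusion}
Let $A$ be a union of layers, whose scales and depths $(m,k)$ lie in a set $\mathcal J$. Lemma~\ref{l:max} and~\eqref{e:ref} give, for $y\ge0$,
\begin{equation}\label{e:master}
\Prob\big(\max_Ah\ge2n-\lambda\big)\le Ce^{-cy}+Ce^{\gamma(\lambda+y)}\sum_{(m,k)\in\mathcal J}\frac{e^{-m/2}\,e^{-c(k-n)^+}}{(1+k)^{1.48}(1+|n-k|)^{3\gamma/4}} .
\end{equation}
By Lemma~\ref{l:res} and~\eqref{e:g}, the vertices of such a layer satisfy
\[
G(x,x)\le n+\tfrac32k+C\sqrt{n(1+m)} .
\]
On $A_\delta$, for small $\delta$, we also have $cn\le G(x,x)\le Cn$. The lower bound follows by comparison with the resistance to distance $cN$ in $\Z^2$.

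The vertices of $A_\delta$ lie in layers with $m+\frac32k\ge\log(1/\delta)-C$. For half-plane patches this holds because they stay away from the boundary. For the others it holds because $e^{l_I}\le C\delta N$. We divide these layers into three classes. The available root time is $2n^2-n\log n+O(n)$. In the first two classes we write it as $t+u$ and use~\eqref{e:cover}, whose second term vanishes in the limit by Lemma~\ref{l:max}.

\emph{Class 1: $m,k\le n^{0.9}$.} We may take $\sigma^2=n+n^{0.96}$. Then $a-1=2n-\lambda$ with $\lambda=\frac34\log n+O(1)$. The factor $e^{\gamma\lambda}$ in~\eqref{e:master} is cancelled by $(1+|n-k|)^{3\gamma/4}$. What remains of the sum is the tail of a convergent series. So the bound tends to zero when $N\to\infty$, then $\delta\to0$, then $y\to\infty$.

\emph{Class 2: $m\le n^{0.9}<k\le1.01n$.} We may take $\sigma^2=2.6n$. Then $\lambda=1.15\log n+O(1)$, so $e^{\gamma\lambda}=O(n^{1.14})$. The terms with $k\le n/2$ sum to $O(n^{-0.432-0.7425})$, and the others to $O(n^{-1.22})$. So the bound tends to zero when $N\to\infty$ and then $y\to\infty$.

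\emph{Class 3: $m>n^{0.9}$ or $k>1.01n$.} The sum in~\eqref{e:master} is $O(e^{-cn^{0.9}})$. Taking $\lambda=\log n$ and $y=\log^2n$ bounds the probability by $o(1/n)$. Here~\eqref{e:naive} suffices.

Adding the three contributions proves Proposition~\ref{p:bdry}.\qed

\section{Proof of Theorem~\ref{t:B}}\label{s:B}

\emph{The domain.} Put $p:=\pi/(2\arctan L)\in(1,2)$. Choose $d\in(0,1)$ with $1+\sqrt d>p$, and let $\alpha:=(1-d)/p$. Then
\begin{equation}\label{e:gain}
\sqrt d>1-\alpha .
\end{equation}
Let $\mathcal C\subset[0,1]$ be the self-similar Cantor set with two pieces of ratio $\lambda=2^{-1/d}$, and let $\pi_{\mathcal C}$ be its natural measure. Define $\Phi$ on $\HH$ by
\[
\Phi'(z)=\Big(1+\int\frac{i\,\pi_{\mathcal C}(dt)}{z-t}\Big)^{1/p}.
\]
The bracket has real part at least $1$, so $|\arg\Phi'|\le\arctan L$ and $\operatorname{Re}\Phi'\ge c$. The measure of an interval of length $y$ is at most $Cy^d$, and at least $cy^d$ if it is centered on $\mathcal C$. Hence, for $y\le1$,
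\[
|\Phi'(t+iy)|\le Cy^{-\alpha}\ \text{ for }t\in\R,\qquad|\Phi'(t+iy)|\asymp y^{-\alpha}\ \text{ for }t\in\mathcal C .
\]
So $\Phi$ is a homeomorphism of $\ol\HH$ onto the closed region above an $L$-Lipschitz graph. It extends analytically across $\R\setminus\mathcal C$, with nonzero derivative. Let $D$ be the image of a smooth Jordan domain in $\HH$ which contains $\HH\cap B(0,3)$. Choose the additive constant in $\Phi$ so that $0\in D$. Then $D$ is $L$-Lipschitz.

\emph{Resistances.} Let $m$ be the largest integer such that $y:=\lambda^m$ satisfies $Ny^{1-\alpha}\ge C$, with $C$ large. Then $\log(1/y)=n/(1-\alpha)+O(1)$. For a large constant $m_0$, let $t$ range over the left endpoints of the intervals of generation $m-m_0$ of $\mathcal C$. Let $x_t$ be a vertex nearest to $N\Phi(t+iy)$. By Koebe's theorem $x_t$ is deep, and the unit square centered at $x_t$ lies in $N\Phi(B(t+iy,y/2))$.

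For $t\ne t'$ put $\Delta=|t-t'|$ and
\[
w(z):=\log_+\frac{\Delta/2}{|z-t|\vee2y}-\log_+\frac{\Delta/2}{|z-t'|\vee2y}.
\]
Then $\frac1{2\pi}\int_\HH|\nabla w|^2=l$, where $l:=\log(\Delta/4y)$. Let $u(x)$ be the average of $w\circ\Phi^{-1}(\cdot/N)$ over the unit square centered at $x\in\G_N$. These squares lie in $ND$, so Jensen's inequality and conformal invariance give $\cE(u)\le l$. Also $u(x_t)-u(x_{t'})=2l$. Therefore $R(x_t,x_{t'})\ge4l$.

If the last interval containing both $t$ and $t'$ has generation $j$, then $\Delta\ge(1-2\lambda)\lambda^j$. So for large $m_0$,
\[
R(x_t,x_{t'})\ge4(m-m_0-j)\log(1/\lambda).
\]
The right-hand side is the variance of the corresponding increment of a binary branching random walk with step variance $2\log(1/\lambda)$ and depth $m-m_0$.

\emph{Conclusion.} Root $\G_N$ at the origin. By the Sudakov--Fernique inequality and the first order of the maximum of a branching random walk,
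\[
\E\max_th(x_t)\ge(1-o(1))\,2m\sqrt{\log2\cdot\log(1/\lambda)}=(1-o(1))\frac{2\sqrt d}{1-\alpha}\,n .
\]
Deep vertices have $G(x,x)\le Cn$. So by~\eqref{e:gain}, Gaussian concentration and symmetry, there is $\eps>0$ such that $\min h\le-a$ with probability tending to one, where $a:=2(1+\eps)n$.

Zhai's theorem~\cite[Theorem~3.1]{Zhai} states that the field $\sqrt{2\ell_{a^2/2}}$ is stochastically dominated by $(a+h)^+$. Hence, with probability tending to one, some vertex is unvisited at level $a$.

The time spent by then at deep vertices has mean $(1-o(1))|\G_N|a^2/2$. Its variance is $a^2\sum_{x,x'\text{ deep}}G(x,x')=O(n^3N^4)$. So the elapsed time is at least $(1-o(1))|\G_N|a^2/2$ in probability. Dividing by $2\pi$ to return to unit rates proves the theorem.\qed

\begin{thebibliography}{99}\small
\bibitem{Abe} Y.~Abe. Second-order term of cover time for planar simple random walk. \emph{J. Theoret. Probab.} 34 (2021).
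\bibitem{Aid} E.~A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41 (2013).
\bibitem{AIM} K.~Astala, T.~Iwaniec, G.~Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton, 2009.
\bibitem{BK} D.~Belius, N.~Kistler. The subleading order of two dimensional cover times. \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{BRZ} D.~Belius, J.~Rosen, O.~Zeitouni. Tightness for the cover time of the two dimensional sphere. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{BL} M.~Biskup, O.~Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{BZ} M.~Bramson, O.~Zeitouni. Tightness for a family of recursion equations. \emph{Ann. Probab.} 37 (2009).
\bibitem{Cha} S.~Chatterjee. An error bound in the Sudakov--Fernique inequality. arXiv:math/0510424.
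\bibitem{CLS} A.~Cortines, O.~Louidor, S.~Saglietti. A scaling limit for the cover time of the binary tree. \emph{Adv. Math.} 391 (2021).
\bibitem{DPRZ} A.~Dembo, Y.~Peres, J.~Rosen, O.~Zeitouni. Cover times for Brownian motion and random walks in two dimensions. \emph{Ann. of Math.} 160 (2004).
\bibitem{DRZ} A.~Dembo, J.~Rosen, O.~Zeitouni. Limit law for Brownian cover time of the two dimensional torus. arXiv:2610.03555.
\bibitem{DLP} J.~Ding, J.~Lee, Y.~Peres. Cover times, blanket times, and majorizing measures. \emph{Ann. of Math.} 175 (2012).
\bibitem{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield, V.~Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.} 330 (2014).
\bibitem{EKMRS} N.~Eisenbaum, H.~Kaspi, M.~Marcus, J.~Rosen, Z.~Shi. A Ray--Knight theorem for symmetric Markov processes. \emph{Ann. Probab.} 28 (2000).
\bibitem{HS} Y.~Hu, Z.~Shi. Minimal position and critical martingale convergence in branching random walks, and directed polymers on disordered trees. \emph{Ann. Probab.} 37 (2009).
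\bibitem{HRV} Y.~Huang, R.~Rhodes, V.~Vargas. Liouville quantum gravity on the unit disk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018).
\bibitem{Kal} O.~Kallenberg. \emph{Random Measures, Theory and Applications}. Springer, 2017.
\bibitem{Ken} C.~Kenig. Weighted $H^p$ spaces on Lipschitz domains. \emph{Amer. J. Math.} 102 (1980).
\bibitem{LL} G.~Lawler, V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge, 2010.
\bibitem{LJ} Y.~Le Jan. \emph{Markov Paths, Loops and Fields}. Lecture Notes in Math. 2026, Springer, 2011.
\bibitem{LS24} O.~Louidor, S.~Saglietti. Tightness for the cover time of wired planar domains. arXiv:2406.11034.
\bibitem{LS26} O.~Louidor, S.~Saglietti. A limit in law for the cover time and last visited vertex of wired planar domains. arXiv:2602.21277.
\bibitem{Pow} E.~Powell. Critical Gaussian multiplicative chaos: a review. \emph{Markov Process. Related Fields} 27 (2021).
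\bibitem{Wer} W.~Werner. On the spatial Markov property of soups of unoriented and oriented loops. arXiv:1508.03696.
\bibitem{Won} M.~D.~Wong. Tail universality of critical Gaussian multiplicative chaos. arXiv:1912.02755.
\bibitem{Zhai} A.~Zhai. Exponential concentration of cover times. \emph{Electron. J. Probab.} 23 (2018).
\bibitem{Zhou} Y.~Zhou. A limit law for the cover time of the two-dimensional discrete torus. arXiv:2610.01852.
\end{thebibliography}
\end{document}
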